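\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\Xb}{\bar X}
\newcommand{\Sb}{\bar\Sigma}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Spectral curves and the stable reduction of Galois covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p>\max(n,3)$ be a prime dividing $q-1$. To a $\GL_n(q)$-cover of a $p$-adic curve with good reduction we attach a spectral curve in characteristic $p$. We classify the covers whose spectral curve is irreducible with squarefree discriminant. They correspond, Galois equivariantly, to certain abelian covers of lifts of the spectral curve, and are obtained from these by inserting Airy tails. The covers need not be rigid, and the Sylow $p$-subgroup need not be cyclic. The result applies to all but a fraction $O(1/p)$ of the three point $\GL_3(q)$-covers with split regular branch cycles.
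\end{abstract}

\section*{Introduction}

A Galois cover of a curve is described by a tuple of elements of a finite group $G$, but its arithmetic is hard to read off from this tuple. At a prime $p$ dividing $|G|$, the main tool is stable reduction. If $p$ divides $|G|$ exactly once, Raynaud \cite{Ray} and Wewers \cite{Wew} describe the stable reduction of a three point cover by a logarithmic differential and a set of tail covers, and Wewers shows that such data can be lifted. Bouw and Wewers \cite{BW} make this explicit for $G=\SL_2(p)$ and recover the reduction of the modular curves of level $p$. Their classification has recently been applied to Markoff surfaces \cite{Chen}.

As explained in \cite{BW}, the method rests on two properties of $\SL_2(p)$: its three point covers are rigid, and its Sylow $p$-subgroup has order $p$. Obus \cite{Ob1,Ob2} has extended much of the structure theory to cyclic Sylow subgroups. For nonsolvable groups with neither rigidity nor a cyclic Sylow subgroup, we know of no comparable classification.

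\vspace{1ex}
This paper gives one for $G=\GL_n(q)$, at primes $p>\max(n,3)$ which divide $q-1$. The base curve $X$ may have any genus and any number of branch points, and the Sylow subgroup is $(\ZZ/p^m)^n$ with $m$ arbitrary. A cover gives rise to $n$ logarithmic differentials, which cut out a spectral curve over the special fiber $\Xb$. Only finitely many such curves occur. We call one {\em regular} if it is irreducible and its discriminant is squarefree, in the sense of Definition \ref{datumdef}.

Our main result, Theorem \ref{main}, determines all covers with a given regular spectral curve $\Sb$ and given branch classes. Each is induced from a character of the fundamental group of a punctured lift of $\Sb$, except on explicit small disks, where it is built from Katz's Airy sheaf. If $\Sb$ has genus $g$, the number of these covers is
\[
   \mu\,(q-1)^{2g}/p^{g},
\]
where $\mu$ is a multiplicity which equals $1$ exactly when $\Sb$ is ordinary. The classification is equivariant for the local Galois group. Thus the Galois action on these nonrigid covers is described by division points on Jacobians. It also follows that their $\ell$-adic deformation spaces are formal tori, on which the Galois group acts through the Tate module of $\Sb$ (Corollary \ref{torus}).

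For large $p$, we show that almost all covers with split regular branch cycles have a regular spectral curve in two cases: three point covers with group $\GL_3(q)$, and $\GL_2(q)$-covers of a general marked curve. We give nonrigid examples in every rank, but we do not prove that regular spectral curves predominate for all $n$. Primes dividing $q$ are not treated.

\vspace{1ex}
Several ideas are borrowed. The differentials generalize the deformation data of \cite{Wew}, and the induced covers are versions of the auxiliary covers of \cite{Ray}. Locating the extra branch point of an auxiliary cover is also a central step in \cite{Ob2}. The shape of the theorem comes from complex geometry, namely from the spectral curves of Hitchin \cite{Hit} and the nonabelianization map of Gaiotto, Moore and Neitzke \cite{GMN}. What replaces rigidity is the observation that a regular cover is rigid on each residue disk. We prove this by Katz's Euler characteristic argument \cite{KaRLS}, applied to the formula of Kato \cite{Kato} and Huber \cite{Hub}.

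Section 1 defines the spectral datum of a cover. Section 2 describes regular covers on a residue disk, and Section 3 constructs the relevant lifts of the spectral curve. The classification is proved in Section 4. In Section 5 we estimate how many covers it accounts for.

\section{The spectral datum}

Let $p\geq5$ be a prime and $2\leq n<p$. Let $\Lambda$ be a finite commutative local ring with residue field $\FF_q$. Suppose that $p^m$ exactly divides $q-1$, with $m\geq1$. The main case is $\Lambda=\FF_q$. We have $\Lambda^\times=\mu_{p^m}\times\Lambda'$, with $\Lambda'$ of order prime to $p$. Since $n<p$, the diagonal subgroup $\mu_{p^m}^n$ is a Sylow $p$-subgroup of $\GL_n(\Lambda)$.

Let $K/\mathbb Q_p$ be a finite extension with ring of integers $R$, and put $k=\bar\FF_p$. Let $X_R$ be a smooth projective curve over $R$ with geometrically connected fibers, and $S$ a finite set of disjoint sections. We write $X$ for the analytic curve over $\mathbb C_p$ and $(\Xb,\bar S)$ for the special fiber over $k$. For $x\in\Xb$, let $D_x$ be the residue disk. We choose a local parameter $t$ on the smooth model at $x$, vanishing along $S$ if $x\in\bar S$.

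A {\em local system} is a locally constant \'etale sheaf of free $\Lambda$-modules of finite rank. On $X-S$ we consider algebraic local systems. Those of rank $n$ are the $\GL_n(\Lambda)$-covers of $X$, not necessarily connected, which are unbranched outside $S$.

Fix a compatible system of roots of unity in $\bar K$. It defines canonical generators of local monodromy and a generator $\zeta$ of $\mu_{p^m}(\bar K)$. We identify the latter group with $\mu_{p^m}\subset\Lambda^\times$. If the $p$-part of $\alpha\in\Lambda^\times$ is $\zeta^a$, we call $a\in\ZZ/p^m$ the {\em exponent} and $\bar a\in\FF_p$ the {\em residue} of $\alpha$.

We fix a {\em class vector} ${\bf C}=(C_s)_{s\in S}$ of conjugacy classes of diagonal matrices whose determinants have product $1$. We always assume that
\begin{equation}\label{sep}
 \text{distinct eigenvalues of the same class $C_s$ have distinct residues.}
\end{equation}
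We also assume that $K$ contains $\zeta$ and the roots of unity of the orders of the $C_s$. For $x\in\Xb$ we put $C_x=C_s$ if $x$ is the reduction of $s$, and $C_x=\{1\}$ otherwise.

Let $\F$ be a local system with class vector ${\bf C}$. Let $I$ be its inertia group at the Gauss point of $X$, that is, at the generic point of $\Xb$. This is a $p$-group, so it acts through $n$ characters with values in $\mu_{p^m}$. By Kummer theory they are given by the $p^m$th roots of units $u_1,\dots,u_n$ in the maximal unramified extension of the completed function field. We put
\[
    \omega_i={\rm d}\bar u_i/\bar u_i .
\]
These are well-defined differentials of $k(\Xb)^{\rm sep}$, permuted by its Galois group.

\begin{defn}\label{datumdef}
A {\em spectral datum} of type ${\bf C}$ is a Galois stable unordered $n$-tuple of logarithmic differentials $\omega_i$ of $k(\Xb)^{\rm sep}$ such that at every place above every $x\in\Xb$ we have
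\[
    \omega_i=(\bar a_i/t+y_i)\,{\rm d}t,\qquad y_i\text{ integral}.
\]
Here $\bar a_1,\dots,\bar a_n$ are the residues of the eigenvalues of $C_x$, in a suitable order. Put
\[
   \disc_x=\prod_{i\neq j,\ \bar a_i=\bar a_j}(y_i-y_j).
\]
The datum is {\em regular} if the $\omega_i$ form one Galois orbit of length $n$, and $\disc_x$ has at most a simple zero for $x\notin\bar S$ and is a unit for $x\in\bar S$.
\end{defn}

\begin{prop}\label{hitchin}
\begin{itemize}
\item[(i)] There are only finitely many spectral data of type ${\bf C}$.
\item[(ii)] The differentials attached to any local system with class vector ${\bf C}$ form a spectral datum of type ${\bf C}$.
\end{itemize}
\end{prop}

Before the proof we recall some facts about disks. The {\em boundary} of an open (resp.\ closed) disk is a sufficiently thin annulus just inside (resp.\ outside) it. The monodromy group of a cover on the boundary is the stabilizer of a point of the residue curve above the adjacent Gauss point. It contains the inertia group at that Gauss point.

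A local system on a closed disk has {\em good reduction} if it is the lift of a local system on $\mathbb A^1_k$. By purity, this holds if and only if the inertia group at the Gauss point of the disk acts trivially. Such a lift extends to a slightly larger disk. Its monodromy on the boundary is the local monodromy of the reduction at $\infty$.

Let $\V$ be a local system of $\FF_q$-vector spaces on such a boundary, trivialized by a finite cover of $X$. Then $\V$ is trivialized by a Galois cover, with group $H$, which is an annulus with a parameter $w$ oriented like $t$. For $1\neq\gamma\in H$, let $cw^{-i(\gamma)}$ be the dominant term of $\gamma(w)/w-1$. The Swan conductor is
\[
   \sw\V=\frac1{|H|}\sum_{\gamma\neq1}i(\gamma)\,({\rm rk}\,\V-{\rm tr}\,\gamma).
\]
The sum is over the elements of $p$-power order, and tr is the Brauer trace. On the boundary of a closed disk with good reduction, this is the usual Swan conductor at $\infty$.

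We use two cases of the formula of Kato and Huber (\cite[\S6]{Kato}, \cite{Hub}). In the first, $\V$ is defined on $D_x-S$ and $j$ is the inclusion into $D_x$. In the second, $\V$ is defined on the complement $W$ of $e$ disjoint closed disks $E_i$ in $D_x$. With $\chi=h^0-h^1$, we have
\begin{align}
 \chi(D_x,j_*\V)&=\dim\,(j_*\V)_{t=0}-\sw_{D_x}\V,\label{chi1}\\
 \chi(W,\V)&=(1-e)\,{\rm rk}\,\V-\sw_{D_x}\V+\textstyle\sum_i\sw_{E_i}\V.\label{chi2}
\end{align}

Consider a Kummer cover $v^{p^m}=u$ of the boundary of $D_x$ with ${\rm d}\bar u\neq0$. Then ${\rm d}\bar v\neq0$. If $\gamma(v)=\zeta'v$, Taylor's formula shows that $\gamma(w)/w-1$ has the same dominant term as $(\zeta'-1)\,{\rm d}\log w/{\rm d}\log v$. So $i(\gamma)=\ord_x({\rm d}\log\bar u/{\rm d}\log t)$ for all $\gamma\neq1$, and this is the Swan conductor of the Kummer character. Moreover, $\sw$ is additive and is multiplied by the degree under tame base change. Hence
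\begin{equation}\label{sw}
    \sw_{D_x}\V=\textstyle\sum_\nu\ord_x(\eta_\nu/{\rm d}\log t)
\end{equation}
whenever $\V$ becomes, after a tame base change, a sum of trivial characters and of Kummer characters with differentials $\eta_\nu\neq0$. Here $\ord_x t=1$. Note that $\F$ itself becomes a sum of Kummer characters with differentials $\omega_i$, because $p$-subgroups of $\GL_n(\Lambda)$ are diagonalizable.

\begin{proof}[Proof of Proposition \ref{hitchin}]
Put $b_j=\sum_i\omega_i^j\in H^0(\Xb,\Omega(\bar S)^{\otimes j})$. As $n<p$, the sections $b_1,\dots,b_n$ determine the datum, and all $b_j$ are polynomials in them. Extend the Cartier operator by $\mathcal C(\theta^{p}\otimes\eta)=\theta\otimes\mathcal C(\eta)$. Since $\mathcal C(\omega_i)=\omega_i$, we have
\begin{equation}\label{cartier}
    b_j=\mathcal C(b_{pj-p+1}),\qquad 1\leq j\leq n.
\end{equation}
Give the coordinates $B_\nu$ of $b_j$ the weight $j$. Then \eqref{cartier} reads $B_\nu^p=F_\nu(B)$, where $F_\nu$ has smaller weight than $B_\nu^p$. These equations define a finite $k$-scheme. This proves (i).

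Let $\alpha$ be an eigenvalue of $C_x$, with multiplicity $n_\alpha$ and residue $\bar a$. Twist $\F\otimes\FF_q$ on $D_x-S$ by the Kummer character of a power of $t$ with local monodromy $\alpha^{-1}$, and by the character of $(1+ct)^{1/p^m}$, with $\bar c$ general. All differentials of the twist are nonzero, so $h^0=0$. Put $\theta_i=\omega_i/{\rm d}\log t$. Then \eqref{chi1} and \eqref{sw} give
\[
  n_\alpha\leq\sum_i\ord_x\Bigl(\theta_i-\bar a+\frac{\bar ct}{1+\bar ct}\Bigr)
     =\sum_i\min\bigl(1,\ord_x(\theta_i-\bar a)\bigr).
\]
So at least $n_\alpha$ of the $\theta_i-\bar a$ have positive order. By \eqref{sep} and $\sum n_\alpha=n$, exactly $n_\alpha$ do. The inequality now forces each of these orders to be at least $1$. This proves (ii).
\end{proof}

Until the end of Section 4 we fix a regular spectral datum. It defines a smooth connected curve $\Sb$, of genus $g$, a map $\bar\phi:\Sb\to\Xb$ of degree $n$, and a logarithmic differential $\omega$ on $\Sb$ whose conjugates are the $\omega_i$. We write ${\rm Loc}(\omega)$ for the set of isomorphism classes of local systems with class vector ${\bf C}$ and this datum. They are absolutely irreducible, since the characters of $I$ are distinct and are permuted transitively.

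At $x\in\bar S$ the pairs $(\bar a_i,y_i(x))$ are distinct, so $\bar\phi$ is \'etale above $x$. For $P$ above $x$, let $\alpha_P$ be the eigenvalue of $C_x$ with residue ${\rm res}_P\,\omega$.

The branch points $x_1,\dots,x_N$ of $\bar\phi$ are the zeros of the discriminant. Above each there is one ramification point, of index two, so $N$ is even. At such a point write $t=z^2$ and $\iota(z)=-z$. Then
\begin{equation}\label{double}
   \omega-\iota^*\omega\ \text{ has a zero of order exactly two at }z=0.
\end{equation}

\section{Airy tails}

The first lemma says that regular local systems are rigid on every residue disk.

\begin{lem}\label{rigid}
Suppose that $\F,\F'\in{\rm Loc}(\omega)$ are isomorphic on the boundary of $D_x$. Then every homomorphism $\F\to\F'$ on the boundary extends uniquely to $D_x-S$. In particular,
\[
    \F|_{D_x-S}=\bigoplus_{\bar\phi(P)=x}\F_P,
\]
where the rank of $\F_P$ is the ramification index of $P$.
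\end{lem}

\begin{proof}
Let $\nu=|\bar\phi^{-1}(x)|$. The monodromy group of the boundary contains $I$ and permutes its $n$ eigenlines with $\nu$ orbits. So the homomorphisms on the boundary form a free module of rank $\nu$, and the same holds after reduction to $\FF_q$. Put $\V={\rm Hom}(\F,\F')\otimes\FF_q$. By \eqref{sw},
\[
  \sw_{D_x}\V=\sum_\alpha n_\alpha(n_\alpha-1)+\ord_x\disc_x=\sum_\alpha n_\alpha^2-\nu .
\]
Hence $\chi(D_x,j_*\V)=\nu$. Since $h^0\leq\nu$, we get $h^0=\nu$ and $h^1=0$.

A composition series of $\Lambda$ gives a filtration of $j_*{\rm Hom}(\F,\F')$. Its graded pieces are $j_*\V$, because distinct eigenvalues of $C_x$ remain distinct in $\FF_q$. So this sheaf has $|\Lambda|^\nu$ sections, and the injective restriction map to the boundary is bijective. For the last claim, extend the $\nu$ projectors.
\end{proof}

Let $\phi$ be the double cover $t=z^2$ of an annulus, or of ${\rm Spec}\,k((1/t))$. Write $\kappa$ for the tame rank one system upstairs with monodromy $-1$. The formula for the determinant of an induced character shows that, for $\K$ of rank one,
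\begin{equation}\label{det}
  \det\phi_*\K=1\iff \K=\K^-\otimes\kappa,\quad
  \K^-\text{ of $p$-power order},\quad \iota^*\K^-=(\K^-)^{-1}.
\end{equation}
Let $\mathcal L_f$ be the Artin--Schreier sheaf of a polynomial $f$.

\begin{lem}\label{airy}
Let $f=az^3+bz\in k[z]$ with $a\neq0$. There is a local system of rank two on $\mathbb A^1_k$ whose local monodromy at $\infty$ is $\phi_*(\mathcal L_f\otimes\kappa)$.
\end{lem}

\begin{proof}
The Fourier transform of $\mathcal L_{z^3}$ is lisse of rank two on $\mathbb A^1_k$, with both slopes at $\infty$ equal to $3/2$ \cite[Theorem 17]{KaAiry}. Choose a lattice and pass to $\Lambda$-coefficients. The determinant has $p$-power order and slope at most one. So a twist makes it trivial without changing the slopes.

Wild inertia now has two eigenlines. By the Hasse--Arf theorem they are interchanged by the inertia group. By \eqref{det} and $3<p$, the local monodromy has the required form for some odd cubic $f$. Scaling $t$ scales $z$, and $t\mapsto t+c$ replaces $b$ by $b+3ac/2$. So every odd cubic occurs.
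\end{proof}

We call these local systems {\em Airy sheaves}. Now let $\F\in{\rm Loc}(\omega)$, let $P$ be a ramification point above $x$, and put $D=D_x$. Being defined on a disk, $\det\F_P$ has $p$-power order. So $\F_P=\mathcal N\otimes\A$, with $\mathcal N$ of rank one and $p$-power order and $\det\A=1$.

\begin{lem}\label{tail}
There is a closed disk $E\subset D$ with the following properties.
\begin{itemize}
\item[(i)] $\A$ has good reduction on $E$.
\item[(ii)] On $D-E$ we have $\A=\phi_*(\K^-\otimes\kappa)$ as in \eqref{det}, where $\phi$ is the connected double cover. The Swan conductor of $\K^-$ above the boundary of $E$ is $3$.
\end{itemize}
Any two such disks meet.
\end{lem}

\begin{proof}
Choose a semistable model of a Galois cover trivializing $\F$, whose quotient dominates the smooth model of $X$ and has a component inside $D$. Call a component inside $D$ {\em wild} if its generic inertia group acts nontrivially on $\A$. Let $E_1,\dots,E_e$ be the maximal closed disks belonging to components which are not wild. Then $\A$ has good reduction on each $E_i$. The complement $W=D-\bigcup E_i$ is covered by the tubes of wild components and by the annulus adjacent to $\Xb$, on which $I$ acts nontrivially.

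A nontrivial $p$-subgroup of $\SL_2(\Lambda)$ has two eigenlines, which its normalizer permutes. So $\A$ carries an unordered pair of lines on each set of this covering. On an overlap, the two inertia groups are normal in the stabilizer of the node and generate a $p$-group, so the two pairs agree. We obtain an \'etale double cover $\phi$ of $W$ with $\A=\phi_*\K$. Then
\[
   {\rm End}(\A)\otimes\FF_q=\phi_*\FF_q\oplus\V,\qquad
   \V=\phi_*(\K\otimes\iota^*\K^{-1})\otimes\FF_q .
\]
By \eqref{sw} and \eqref{double} we have $\sw_D\V=3$. Also $h^0(W,\V)=0$. With $h_i=\sw_{E_i}\V$, formula \eqref{chi2} gives
\begin{equation}\label{vc}
    \textstyle\sum_i(h_i-2)\leq1 .
\end{equation}

The reduction of ${\rm End}(\A)\otimes\FF_q$ on $E_i$ has Euler characteristic $4-h_i$ on $\mathbb A^1_k$. Its $h^0$ is at most the dimension of the invariants on the boundary. This dimension is $2$ if $\phi$ splits there, and $1$ otherwise. So $h_i\geq2$ in the split case and $h_i\geq3$ in the nonsplit case.

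The cover $\phi$ is nonsplit on the boundary of $D$, and $D$ has no connected \'etale double cover. Hence some $E_i$ is nonsplit. By \eqref{vc} there is exactly one such disk $E$, it has $h_i=3$, and all others have $h_i=2$. On the others $h^0=2$ and $h^1=0$, so the two projectors extend over $E_i$ as in Lemma \ref{rigid}. Thus $\phi$ and $\K$ extend to $D-E$, and (ii) follows from \eqref{det}.

If two disjoint disks satisfied (ii), their double covers would glue to a connected \'etale double cover of $D$. This proves the last claim.
\end{proof}

The radius of $E$ will be read off from the next lemma. Choose $\pi$ with $\pi^{p-1}=-p$, and put
\[
     r_0=|p^m\pi|^{1/3},\qquad r_1=|\pi|^{1/3}.
\]
Since $m(p-1)>3$, we have
\begin{equation}\label{small}
     |p^m|<|p^m|/r_1<r_0^2 .
\end{equation}

\begin{lem}\label{kummer}
Let $u\in1+z\OO_{\mathbb C_p}[[z]]$ satisfy $u(z)u(-z)=1$ and $\ord_z(\bar u-1)=3$. Let $r<1$. The character of $u^{1/p^m}$ has good reduction with Swan conductor $3$ on $|z|\leq r$ if and only if $r=r_0$ and $|u'(0)|\leq r_0^2$. The reduction is then $\mathcal L_f$ for an odd cubic $f$.
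\end{lem}

\begin{proof}
In the open unit disk $u-1$ has three zeros $0,\pm b$, counted with multiplicity. So its norm on $|z|\leq r$ is $r\max(|u'(0)|,r^2)$. If this is at most $|p^m\pi|$, write $u=1+p^m\pi f$. The character then has good reduction, given by $y-y^p=\bar f$. Here $\bar f$ is odd of degree at most $3$, and has degree $3$ exactly under the stated conditions.

Conversely, good reduction implies that $u=v^{p^m}$ on $|z|<r$, with $v(0)=1$. The image of $v$ is an open disk. It cannot contain all $p$th roots of unity, because $u-1$ has only $3<p$ zeros. So $|v-1|<|\pi|$, and the norm of $u-1$ is at most $|p^m\pi|$.
\end{proof}

\section{Lifting the spectral curve}

After a finite unramified extension of $K$, we may assume that $\bar\phi$, $\omega$, the points above $\bar S$, and the ramification points with their parameters $z$ are defined over the residue field of $K$.

Let $t_j$ be the parameter at $x_j$, and put $A=R[[\tau_1,\dots,\tau_N]]$. The tame cover $\bar\phi$ has a unique lift $\phi:\Sigma_A\to X_A$ branched along the sections $t_j=\tau_j$. At the ramification points we have parameters $z_j$ with $z_j^2=t_j-\tau_j$. The points $P$ above $\bar S$ lift to sections. Choose integers $a_P$ with sum zero which represent the exponents of the $\alpha_P$, and put $\Delta=\sum a_PP$.

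Let $J$ be the Jacobian of $\Sigma_A$, and let $T\subset J$ be the scheme of line bundles $L$ with $L^{p^m}\cong\OO(\Delta)$. It is finite and flat over $A$, and \'etale in characteristic zero. If $e$ is a local generator of $L$, write the section $1$ of $\OO(\Delta)$ as $u\,e^{p^m}$. The functions $u$ have two uses.
\begin{itemize}
\item On a geometric fiber $\Sigma_\tau$ in characteristic zero, their $p^m$th roots define a $\mu_{p^m}$-valued local system $\K_L$, with exponent $a_P$ at $P$ and unramified elsewhere. Every such system comes from a unique $L$.
\item Modulo $p^m$, the forms ${\rm d}u/u$ glue to a relative differential $\omega_L$.
\end{itemize}
Let $T^\omega$ be the union of the connected components of $T$ at whose closed point $\omega_L=\omega$. Choose functions $\epsilon_j$ on $T^\omega$ with
\[
    \epsilon_j\equiv(\omega_L/{\rm d}z_j)|_{z_j=0}\pmod{p^m},
\]
and define
\[
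    Z=\{\epsilon_1=\dots=\epsilon_N=0\}\subset T^\omega .
\]
Modulo $p^m$, these equations say that $\omega_L$ is a section of $\phi^*\Omega_X(S)$, as the tautological form of a spectral curve should be. The scheme $Z$ depends on $\Lambda$ and ${\bf C}$ only through $m$ and the exponents $a_P$.

Let $M'$ be the scheme over $k[[\tau]]$ of differentials $\omega'$ on $\Sigma_\tau$ with at most simple poles, located at the points $P$ and of residue $\bar a_P$, such that ${\rm d}+\omega'$ has $p$-curvature zero. Let $M$ be the local scheme at $\omega$ of the locus where $\omega'$ vanishes along the ramification sections. Thus $M$ is the deformation space of the spectral datum in characteristic $p$.

\begin{prop}\label{lift}
\begin{itemize}
\item[(i)] The scheme $M$ has finite length $\mu\geq1$. We have $\mu=1$ if and only if $\Sb$ is ordinary.
\item[(ii)] The scheme $Z$ is finite and flat over $R$, of degree $\mu\,p^{(2m-1)g}$.
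\end{itemize}
\end{prop}

\begin{proof}
Over $k[[\tau]]$ write $[p]=V\circ F$ on $J$, where $V:J^{(p)}\to J$ is pullback by the relative Frobenius of the curve. A point of $M'$ is a connection on $\OO(\Delta)$ with $p$-curvature zero. By Cartier descent, $M'=V^{-1}(\OO(\Delta))$. In particular, $M'$ is finite over $k[[\tau]]$. The map $L\mapsto\omega_L$ is the base change of $F\circ[p^{m-1}]$ to $M'$. It is therefore finite and flat of degree $p^{(2m-1)g}$.

Suppose that $M$ has positive dimension. Then it has a $k[[h]]$-point with nonconstant $\tau$. The power sums of the conjugates of $\omega'$ are sections of $\Omega(\bar S)^{\otimes j}$ and satisfy \eqref{cartier}. These equations define a finite $k$-scheme, so the power sums are constant. But the $\tau_j$ are zeros of the discriminant, so they are constant too. This contradiction shows that $\mu$ is finite.

Over the \'etale locus of $\bar\phi$, a first order deformation of the datum is $\omega+\varepsilon\eta$. At a ramification point write $\omega'=y\,{\rm d}t$ with $t=z^2+\varepsilon\dot\tau$. Then
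\[
    \eta=(2z\dot y-\dot\tau\,\partial_zy)\,{\rm d}z,
\]
and $\partial_zy\neq0$ at $z=0$ by \eqref{double}. So, apart from the condition on $p$-curvature, first order deformations correspond bijectively to $\eta\in H^0(\Sb,\Omega)$. That condition is $\mathcal C(\eta)=0$. This proves (i).

The special fiber of $Z$ is the inverse image of $M$, and has length $\mu\,p^{(2m-1)g}$. The scheme $T^\omega$ is Cohen--Macaulay of dimension $N+1$. Hence $\epsilon_1,\dots,\epsilon_N$ and a uniformizer of $R$ form a regular sequence, and (ii) follows.
\end{proof}

\section{The reduction of regular covers}

Let $\mathcal P$ be the set of $\Lambda'$-valued rank one local systems on $\Sb$, punctured at the points $P$ above $\bar S$ and at the ramification points, with the following local monodromy. At $P$ it is the prime-to-$p$ part of $\alpha_P$, and at each ramification point it is $-1$. These elements have product $1$, so $\mathcal P$ is a torsor under $H^1(\Sb,\Lambda')$. Every $\K'\in\mathcal P$ lifts uniquely to every $\Sigma_\tau$.

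\begin{thm}\label{main}
The generic fiber of $Z$ is reduced, and there is a bijection
\[
     Z(\bar K)\times\mathcal P\ \xrightarrow{\ \sim\ }\ {\rm Loc}(\omega)
\]
which is ${\rm Gal}(\bar K/K)$-equivariant and functorial in $\Lambda$. In particular,
\[
     |{\rm Loc}(\omega)|=\mu\,|\Lambda^\times|^{2g}/p^g .
\]
Let $\F$ correspond to $((\tau,L),\K')$. Put $\K=\K_L\otimes\K'$ and
\[
     E_j=\{\,|t_j-\tau_j|\leq|p^m\pi|^{2/3}\,\}\subset D_{x_j}.
\]
\begin{itemize}
\item[(i)] Outside the disks $E_j$ we have $\F\cong\phi_*\K$.
\item[(ii)] On $E_j$, the system $\F$ is the direct sum of the restrictions of $\K$ to the $n-2$ unramified sheets and of a rank one twist of a lifted Airy sheaf.
\end{itemize}
\end{thm}

\begin{proof}
{\em Construction of the map.} Let $((\tau,L),\K')$ be given. On the residue disk of the $j$th ramification point, $\K_L$ is given by a unit $u(z)$ with $u(0)=1$, and $\K'=\kappa$. Write
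\[
    u=u^+u^-,\qquad u^\pm=\bigl(u(z)\,u(-z)^{\pm1}\bigr)^{1/2}.
\]
Accordingly $\K_L=\phi^*\mathcal N\otimes\K^-$. By \eqref{double}, $\bar u^--1$ has order three. Since $\epsilon_j=0$, we have $|(u^-)'(0)|=|u'(0)|\leq|p^m|$. So Lemma \ref{kummer} applies, by \eqref{small}.

By Lemma \ref{airy}, $\phi_*(\K^-\otimes\kappa)$ is isomorphic on the boundary of $E_j$ to a lifted Airy sheaf. We glue in this lift, twisted by $\mathcal N$, and keep the other $n-2$ summands of $\phi_*\K$. Doing this for all $j$ gives a local system $\F$ on $X-S$. It is algebraic by GAGA, as nothing was changed near $S$. It lies in ${\rm Loc}(\omega)$ and satisfies (i) and (ii). By Lemma \ref{rigid}, property (i) determines $\F$ up to isomorphism. Equivariance and functoriality follow.

\vspace{1ex}
{\em Auxiliary covers.} Conversely, let $\F\in{\rm Loc}(\omega)$, and let $E_j\subset D_{x_j}$ be disks as in Lemma \ref{tail}. The unordered set of eigenlines of $I$ is defined in a neighborhood of the Gauss point. By Lemmas \ref{rigid} and \ref{tail} it extends to the complement of $S$ and the $E_j$, and has no monodromy around $S$. It defines a finite \'etale cover
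\[
   \phi:\Sigma^\circ\to X-\textstyle\bigcup E_j
\]
and a rank one system $\K^\circ$ on $\Sigma^\circ-\phi^{-1}(S)$ with $\F=\phi_*\K^\circ$.

Let $\tau$ be a point of the polydisk $E=\prod E_j$. Extend $\phi$ over $E_j$ by $z^2=t_j-\tau_j$ and $n-2$ trivial sheets. The resulting cover has degree less than $p$, so it has good reduction. Its reduction is identified with $\bar\phi$ by means of $\omega$. Hence it is $\Sigma_\tau$.

The character $\K^-$ of Lemma \ref{tail} has Swan conductor $3<p$. So above the boundary of $E_j$ it is the lift of $\mathcal L_f$ for a cubic $f$, and it extends over the $z$-disk with good reduction. Thus $\K^\circ$ extends to a system $\K_\tau$ with monodromy $-1$ at the ramification points. The extension is unique. This is clear for the prime-to-$p$ part, and for the $p$-part it follows from \eqref{chi1}: a character on a disk which is trivial on the boundary has $\chi=1$.

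The monodromy of $\K_\tau$ at a point $P$ above $s$ is an eigenvalue of $C_s$ with residue ${\rm res}_P\,\omega$, so it is $\alpha_P$. Therefore $\K_\tau=\K_L\otimes\K'$, for a point $\sigma(\tau)=(\tau,L)$ of $T^\omega$ and some $\K'\in\mathcal P$. Lemma \ref{kummer} shows that $E_j$ has radius $r_0^2$ and that $|(u^-)'(0)|\leq r_0^2$.

\vspace{1ex}
{\em Moving the branch points.} We claim that $\sigma$ is analytic on $E$, and that $(\epsilon_j\circ\sigma)_j$ maps $E$ isomorphically onto the polydisk of radius $r_0^2$ about $0$.

Fix $\tau^0\in E$ and an index $j$. Let $z$ and $u^-$ belong to $\tau^0$, and write
\[
    \lambda=\log u^-=\sum_{\nu\text{ odd}}c_\nu z^\nu .
\]
For $r_0\leq r<r_1$, the norm of $u^--1$ on $|z|\leq r$ is $r^3<|\pi|$. Hence $|c_\nu|\leq r^{3-\nu}$ for all such $r$. Also $|c_3|=1$.

Put $\delta=\tau_j-\tau_j^0$, so that $|\delta|\leq r_0^2$, and let $w^2=t_j-\tau_j$. On $r_0<|w|<r_1$ we have $z=w(1+\delta/w^2)^{1/2}$, and therefore
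\[
   \lambda=\sum_{l\text{ odd}}\beta_l(\delta)\,w^l,\qquad
   \beta_l(\delta)=\sum_{\nu\geq l}c_\nu\binom{\nu/2}{(\nu-l)/2}\delta^{(\nu-l)/2}.
\]
We have $|\beta_l|\leq r^{3-l}$ for $r_0\leq r<r_1$. Write $\lambda=\lambda_++\lambda_-$ according to the sign of $l$. Taking $r=r_0$ shows that $|\lambda_-|<|p^m\pi|$ on $|w|>r_0$. So $\exp\lambda_-$ is a $p^m$th power there. Moreover $|\lambda_+|<|\pi|$ on $|w|<r_1$, so $\exp\lambda_+$ is a unit on this disk.

The family $\Sigma_E$ is the union of $\Sigma^\circ\times E$ and the relative disks $|w|<r_1$. By the preceding estimates, the $p$-part of $\K^\circ$ glues to the characters of $(\exp\lambda_+)^{1/p^m}$, twisted by $\phi^*\mathcal N$. This gives a $\mu_{p^m}$-torsor on $\Sigma_E-\phi^{-1}(S)$ which is constant near $\phi^{-1}(S)$. By GAGA it defines an $\OO(E)$-point of $T$. By uniqueness of the extension this point is $\sigma$, which is thus analytic.

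Let $u_\tau$ be the unit attached to $\sigma(\tau)$. On $|w|<r_1$ we have $u_\tau^-=v^{p^m}\exp\lambda_+$ for a unit $v$, and $|v'(0)/v(0)|\leq1/r_1$. Hence $\epsilon_j(\sigma(\tau))$ differs from $\beta_1(\delta)$ by at most $|p^m|/r_1$. The terms of $\beta_1$ with $\nu\geq5$ are bounded by $r_0^4/r_1^2$. With \eqref{small} we obtain
\[
   \sup_E\,\bigl|\,\epsilon_j\circ\sigma-c_1-\tfrac32c_3(\tau_j-\tau_j^0)\,\bigr|<r_0^2 .
\]
After rescaling to unit polydisks, the map $(\epsilon_j\circ\sigma)_j$ therefore reduces to an affine automorphism of $\mathbb A_k^N$. This proves the claim.

\vspace{1ex}
{\em Conclusion.} By the claim there is exactly one $\tau\in E$ with $\sigma(\tau)\in Z$. The local system constructed from $\K_\tau$ agrees with $\F$ outside the $E_j$, so it is $\F$. Hence the map is surjective.

Suppose that $\F$ is constructed from a system $\K$ on $\Sigma_{\tau'}$. The disks used in that construction satisfy Lemma \ref{tail} and have radius $r_0^2$. So they are the $E_j$. Then $\tau'\in E$, and $\K$ extends $\K^\circ$. It follows that $\K=\K_{\tau'}$ and $\tau'=\tau$. Hence the map is injective.

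In particular, every point of $Z(\bar K)$ lies on a section $\sigma$. As $T$ is \'etale over $A$ in characteristic zero, the claim shows that the $\epsilon_j$ are local coordinates at this point. So $Z_K$ is reduced. The counting formula follows from Proposition \ref{lift} and $|\mathcal P|=(|\Lambda^\times|/p^m)^{2g}$.
\end{proof}

On each residue disk the cover is thus a compositum of Kummer covers and at most one Airy cover. For $n>2$ the Kummer covers contribute further components to the stable reduction, which we do not list. For $n=2$ the projective cover can be described completely.

\begin{cor}\label{pgl2}
Let $n=2$ and $\Lambda=\FF_q$. Let $Y\to X$ be the Galois cover defined by the projective monodromy of $\F\in{\rm Loc}(\omega)$, marked by the points above $S$. The base of its stable reduction consists of $\Xb$ and a chain of $m$ projective lines at each $x_j$. These belong to the disks $|t_j-\tau_j|\leq|p^i\pi|^{2/3}$, for $1\leq i\leq m$.
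\begin{itemize}
\item[(i)] The components above $\Xb$ are purely inseparable of degree $p^m$ over the cyclic cover of $\Sb$ defined by $\K'\otimes\iota^*\K'^{-1}$, where $\iota$ is the involution of $\Sb/\Xb$.
\item[(ii)] For $i<m$, the components above the $i$th line are isomorphic to the curve $y^p-y=z^3$.
\item[(iii)] The last line is a new \'etale tail with ramification invariant $3/2$, carrying the projective Airy cover.
\end{itemize}
\end{cor}

\begin{proof}
Outside the $E_j$, a component of $Y$ is the cyclic cover of $\Sigma_\tau$ defined by $\K\otimes\iota^*\K^{-1}$. This gives (i). At a point different from the $x_j$, the form $\omega_1-\omega_2$ has a simple pole or is a unit. So the inverse image of the residue disk is a union of disks. If $C_s$ is not scalar, each disk above $s$ contains one marked point. If $C_s$ is scalar, then $s$ is not a branch point of $Y$, and we omit it from the marking.

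On $r_0<|z|<1$ we can write $u^--1=w^3$ for a parameter $w$. The cover is then $w^3=v^{p^m}-1$, a tame cover of a domain in the $v$-line. Its components lie above the disks spanned by the cosets of $\mu_{p^e}$ in $\mu_{p^m}$, for $2\leq e\leq m$. There $|w|^3=|p^{m-e+1}\pi|$, and the reduction is $\bar w^3=(y^p-y)^{p^{e-1}}$. This gives (ii). Part (iii) is Theorem \ref{main}(ii).
\end{proof}

For $m=1$ the radius agrees with the one found for three point covers in \cite{Wew}.

The next corollary computes the Galois action on an $\ell$-adic deformation space. The density statement is an analogue, over a $p$-adic field, of a conjecture made by Esnault and Kerz over finite fields \cite{EK}.

\begin{cor}\label{torus}
Let $q$ be a power of an odd prime $\ell$, and let $\F\in{\rm Loc}(\omega)$ have coefficients in $\FF_q$. The deformations of $\F$ which preserve the orders of the local monodromies form a formal torus of dimension $2g$ over $W(\FF_q)$, with points
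\[
    \Lambda\longmapsto H^1(\Sb,1+\mathfrak m_\Lambda).
\]
This identification is equivariant for the stabilizer of $\F$ in ${\rm Gal}(\bar K/K)$. The $\bar\ZZ_\ell$-points with finite Galois orbit are exactly the torsion points, and are Zariski dense.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the Teichm\"uller lift of ${\bf C}$. Since $\F$ is absolutely irreducible, its deformations correspond to the lifts of $\K'$. These form a torsor under the stated group, with the Teichm\"uller lift of $\K'$ as an invariant base point. A point fixed by the Frobenius of a finite field $k'$ is killed by $|{\rm Jac}(\Sb)(k')|$. Conversely, there are finitely many torsion points of each order.
\end{proof}

\section{Three point covers with Galois group $\GL_3(q)$ and other examples}

In this section $\Lambda=\FF_q$. By Theorem \ref{main}, a regular datum accounts for exactly
\begin{equation}\label{homs}
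    \mu\,p^{-g}(q-1)^{2g}\,|{\rm PGL}_n(q)|
\end{equation}
homomorphisms $\pi_1(X-S)\to\GL_n(q)$ with class vector ${\bf C}$. We bound the sum of the multiplicities $\mu$ from below, and compare the result with the character formula of Frobenius.

\begin{thm}\label{gl3}
Let $p\geq5$ divide $q-1$. Consider the triples of elements of $\GL_3(q)$ with product $1$, each with three distinct eigenvalues in $\FF_q$, as local systems on $\PP^1-\{0,1,\infty\}$. All but a fraction $O(1/p)$ of them satisfy \eqref{sep} and have a regular spectral datum of genus one. The implied constant is absolute.
\end{thm}

\begin{proof}
Assume that each class has three distinct residues. We look for $\omega$ of the form
\[
   \omega=w\,{\rm d}x,\quad w=\frac y{x(x-1)},\qquad
   f=y^3+f_1(x)y^2+f_2(x)y+f_3(x)=0,
\]
with $\deg f_i\leq i$. The residues determine $f_1$ and $f_2$, and determine $f_3$ up to adding $h\,x(x-1)$. We get a pencil of plane cubics $\Sigma_h$ with nine distinct base points. The member at $h=\infty$ consists of three concurrent lines.

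We also assume that $f_1^2\neq3f_2$ and that the members with $h\neq\infty$ have at most nodes. In characteristic zero, the cubics with a worse singularity have codimension two. So our assumptions hold for residues outside a fixed hypersurface. For large $p$, this excludes a fraction $O(1/p)$ of the residues, and hence of the class vectors. The pencil is then a rational elliptic surface with one fiber of type IV. The other fibers have $12-4=8$ nodes in total, and the $j$-invariant has degree $8$.

On the generic member, the $p$-curvature of ${\rm d}+\omega$ is a regular section of $\Omega^{\otimes p}$, since the residues lie in $\FF_p$. As ${\rm d}x/f_y$ generates $\Omega$, we have
\begin{equation}\label{Phi}
     w^p+\partial_x^{p-1}w=\Phi(h)\,f_y^{-p}.
\end{equation}
Multiply by $y^{2p}$ and take the trace, using ${\rm Tr}(y^2/f_y)=1$. This gives
\[
   \Phi(h)=\Bigl(\frac{{\rm Tr}\,y^3}{x(x-1)}\Bigr)^p+
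      \partial_x^{p-1}\,\frac{{\rm Tr}\,y^{2p+1}}{x(x-1)} .
\]
The first term has degree $p$ in $h$, and the second has degree at most $(2p+1)/3$. So $\Phi$ is a polynomial of degree $p$. Since $\partial_hw=-1/f_y$, differentiating \eqref{Phi} gives
\[
    \partial_x^{p-1}(1/f_y)=-\Phi'(h)\,f_y^{-p}.
\]
Thus $\Phi'$ is the Hasse invariant of the pencil.

On a nodal member, ${\rm d}x/f_y$ has a simple pole and is not exact, so $\Phi'\neq0$. The Hasse invariant has simple zeros on the moduli stack of elliptic curves \cite{Igusa}. So at a smooth member $\Phi'$ vanishes to order at most $\deg j=8$, and $\Phi$ to order at most $9$. A totally ramified point lies above a zero of $f_1^2-3f_2$, and this zero determines $h$. Hence at most two members have such a point.

We conclude that at least $p-8-2\cdot9$ zeros of $\Phi$, counted with multiplicity, give regular spectral data. The local scheme of $\Phi=0$ at such a zero embeds in $M$, because $\partial_h\omega\neq0$. Therefore $\sum\mu\geq p-26$. By \eqref{homs}, at least $(1-26/p)(q-1)^2|{\rm PGL}_3(q)|$ triples with the given class vector are regular.

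For any three split regular classes in $G=\GL_3(q)$ whose determinants have product $1$, the total number of triples is
\[
    \frac{|G|^2}{(q-1)^9}\sum_\chi\frac{\chi(C_0)\chi(C_1)\chi(C_\infty)}{\chi(1)} .
\]
The linear characters contribute $q-1$ to the sum. All characters are bounded by $6$ on these classes. Of the nonlinear ones, $O(q^2)$ have degree about $q^2$ and $O(q^3)$ have degree about $q^3$, so they contribute $O(1)$. The total is therefore $(q^2+O(q))|{\rm PGL}_3(q)|$. As $q>p$, the theorem follows.
\end{proof}

In rank two we obtain spectral curves of unbounded genus. Let $g_X$ be the genus of $X$.

\begin{thm}\label{gl2}
Fix $g_X$ and $|S|\geq1$ with $2g_X-2+|S|\geq2$. For large $p$ there is a dense open subset of the moduli space of $(\Xb,\bar S)$ on which the following holds. Let $n=2$, let $d_s$ be the difference of the two residues of $C_s$, and suppose that all $d_s$ and all sums $\sum_s\pm d_s$ are nonzero. Then all but a fraction $O(1/p)$ of the homomorphisms with class vector ${\bf C}$ have a regular spectral datum. The implied constant depends only on $g_X$ and $|S|$.
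\end{thm}

\begin{proof}
Put $d=3g_X-3+|S|$. A regular datum has genus $g=g_X+d$. We may assume that $\Xb$ is ordinary. Then there are $p^{g_X}$ choices for $\omega_1+\omega_2$, and it remains to count $Q=(\omega_1-\omega_2)^2$.

Let $\mathcal Q$ be the space of triples $(\Xb,\bar S,Q)$, where $Q$ is a quadratic differential with double poles on $\bar S$ and leading coefficients $d_s^2$. It is an affine bundle of rank $d$ over the moduli space. By the residue theorem, no such $Q$ is a square. Let $\mathcal B\subset\mathcal Q$ be the subscheme where ${\rm d}+\sqrt Q$ has $p$-curvature zero. It is given by $Q=\mathcal C(Q^{(p+1)/2})$. The leading coefficients at $\bar S$ agree automatically, so these are $d$ equations $B_\nu^p=F_\nu(B)$ with $\deg F_\nu<p$. Hence the fibers of $\mathcal B$ have length $p^d$.

Consider the stratum of $\mathcal Q$ where the zeros have orders $k_i$. The Prym variety of the normalized double cover has dimension $\gamma=d-\sum\lfloor k_i/2\rfloor$. Period coordinates \cite[\S2]{BCGGM}, with the residues held fixed, give two facts. The stratum is smooth of dimension $2\gamma+\#\{i:k_i\text{ even}\}$. The Gauss--Manin derivative of $\sqrt Q$ maps its tangent space onto the anti-invariant part of $H^1_{\rm dR}$. By spreading out, both hold for large $p$.

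The derivative of the $p$-curvature is, up to sign and Frobenius twist, the composite of this map with the surjection $\mathcal C:H^1_{\rm dR}\to H^0(\Omega)$. So $\mathcal B$ meets the stratum in a smooth subscheme of codimension $\gamma$, that is, of dimension
\[
     d-\textstyle\sum_i(\lceil k_i/2\rceil-1).
\]
Over a dense open subset of the moduli space, only strata with all $k_i\leq2$ therefore occur.

A tangent vector to $\mathcal B$ makes $\dot Q/\sqrt Q$ locally exact. Then $\dot Q$ vanishes at each double zero of $Q$, so the vector is tangent to the stratum. Thus $\mathcal B$ has the same tangent space as its smooth intersection with the stratum, and locally the two coincide.

It follows that the nonregular part of a general fiber of $\mathcal B$ is contained, as a scheme, in the discriminant hypersurface, which has bounded degree. Comparing leading monomials with the $B_\nu^p$ shows that this part has length $O(p^{d-1})$. At a regular point the fiber embeds in $M$. Hence $\sum\mu\geq p^{g}(1-O(1/p))$.

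Finally, $\GL_2(q)$ has $O(q^2)$ nonlinear irreducible characters. They have degree at least $q-1$ and are bounded by $2$ on the $C_s$. Since $2g_X-2+|S|\geq2$, the formula of Frobenius gives $q^{2g}(1+O(1/q))\,|{\rm PGL}_2(q)|$ homomorphisms in total. Comparison with \eqref{homs} finishes the proof.
\end{proof}

Together with Corollary \ref{pgl2}, this gives the stable reduction of almost all of the associated projective covers.

We end with examples in every rank. Let $\bar a_i,\bar b_i\in\FF_p$ be such that
\[
    x=\prod_{i=1}^n\frac{y-\bar a_i}{y-\bar b_i}
\]
has degree $n$, is simply branched, and is unbranched at $0$, $1$ and $\infty$. For fixed $n$ this holds for all but a fraction $O(1/p)$ of the choices. On the $y$-line, the form $\omega=y\,{\rm d}x/x$ has simple poles with residues in $\FF_p$, so it is logarithmic. It is a regular spectral datum of genus zero for which $C_1$ is a pseudoreflection. Theorem \ref{main} then describes the hypergeometric covers of rank $n$ with these residues. Pulling back by $x\mapsto x^e$, with $e$ prime to $p$, gives regular data of genus $(e-1)(n-1)$, and so nonrigid covers in every rank to which the theorem applies.

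\end{document}
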